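\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\renewcommand{\phi}{\varphi}
\renewcommand{\d}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Radial solutions to the polyharmonic equation]{Uniqueness and intersection properties of solutions to the nonlinear polyharmonic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive radial solutions of $(-\Delta)^m\phi=\phi^p$ for supercritical $p$. For every $m$, we find a distinguished one-parameter family which obeys the Joseph--Lundgren dichotomy: its members are either stable and ordered, or unstable and intersecting infinitely often. If $m\le11$, this family and the explicit singular solution are the only positive radial solutions, for all $n$ and $p$. This fails for each $m\ge12$, where even stable solutions may intersect infinitely often. We also extend the Gidas--Spruck theorem on isolated singularities to all $m\le11$.
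\end{abstract}
\maketitle

\section{Introduction}
Let $m\ge2$ be an integer and consider the positive radial solutions of
\begin{equation}\label{ee}
(-\Delta)^m\phi=\phi^p
\end{equation}
in $\R^n\setminus\{0\}$, where $n>2m$. Those which extend smoothly to the origin are called regular. Unless stated otherwise, $p>\frac{n+2m}{n-2m}$. If we set
\[
\al=\frac{2m}{p-1},\qquad Q(\gamma)=\prod_{j=0}^{m-1}(\gamma+2j)(n-2m-\gamma+2j),
\]
then $(-\Delta)^m|x|^{-\gamma}=Q(\gamma)|x|^{-\gamma-2m}$, so $\Phi=Q(\al)^{1/(p-1)}|x|^{-\al}$ is a singular solution. We call $\phi$ stable if $(-\Delta)^m-p\phi^{p-1}\ge0$ on $C_c^\infty(\R^n)$. The best constant in the Hardy--Rellich inequality is $Q(\frac{n-2m}2)$, see \cite{H}, so $\Phi$ is stable exactly when
\begin{equation}\label{sc}
p\,Q(\al)\le Q\Bigl(\frac{n-2m}2\Bigr).
\end{equation}

In the second-order case, the regular solutions are unique up to scaling and asymptotic to $\Phi$. They are ordered if \eqref{sc} holds and they intersect infinitely often otherwise \cite{JL,W}. For $m=2$, uniqueness and convergence are due to Gazzola and Grunau \cite{GG}, stability and ordering to Karageorgis \cite{K}, and oscillation to Ferrero, Grunau and Karageorgis \cite{FGK}. For general $m$, regular solutions are known to exist \cite{NY}. Stable solutions were studied by Luo, Wei and Zou \cite{LWZ}, using monotonicity formulas for $m=3,4$ and for large $n$. To our knowledge, uniqueness, convergence and the intersection dichotomy have remained open for general $m$.

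We show that the second-order picture is valid for all $n$ and $p$ if and only if $m\le11$. More precisely, for every $m$ there is, up to scaling, exactly one regular solution that approaches $\Phi$ at the rate familiar from $m=1,2$, and it obeys the dichotomy. If $m\le11$, there are no other positive radial solutions apart from $\Phi$, and no assumption at the origin or at infinity is needed for this. If $m\ge12$ and $p,n$ are large, the regular solutions contain a three-parameter family, and stability no longer implies ordering. We do not determine the exact set of $(n,p)$ for which uniqueness fails when $m\ge12$.

Our argument also applies when $\frac n{n-2m}<p<\frac{n+2m}{n-2m}$. It shows, for $m\le11$ and without symmetry assumptions, that every nonremovable isolated singularity is asymptotic to $\Phi$. This is the theorem of Gidas and Spruck \cite{GS} for $m=1$ and of Yang \cite{Y1} for $m=2$. The case $m=3$ is studied by Andrade and Wei \cite{AW}, who raise the problem for general $m$. We do not consider the critical exponent, for which see \cite{FK}.

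The number $12$ has appeared before. The equation $y^{(m)}=|y|^p$, which is related to the formal limit of \eqref{ee} as $n\to\infty$, has blow-up solutions without power asymptotics for large $m$ by Kozlov \cite{Ko}, and for all $m\ge12$ by Astashova and Vasilev; see \cite{AV} and the references there. The same crossing of characteristic roots is behind our negative result.

We start from the Emden--Fowler transformation and the factorization used in \cite{K}. In place of an energy, we use the theory of cyclic feedback systems of Mallet-Paret and Smith \cite{MS}, which attaches an integer level to each solution. This is set up in section~\ref{lev}. Section~\ref{zero} treats level zero for all $m$. Section~\ref{pos} excludes periodic solutions of positive level for $m\le11$, by means of an inequality on the circle. The main results are Theorems \ref{main}--\ref{gs} in section~\ref{mr}.

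\section{Oscillation levels}\label{lev}
Write $\phi=\Phi\cdot W(t)$ with $t=2\log|x|$. Then \eqref{ee} becomes
\begin{equation}\label{ode}
P(\d_t)W=W^p,\qquad P(\la)=\prod_{j=0}^{m-1}\Bigl(1-\frac\la{a_j}\Bigr)\Bigl(1+\frac\la{b_j}\Bigr),
\end{equation}
where $a_j=a+j$, $b_j=b+j$, $a=\al/2$ and $b=(n-2m-\al)/2$. Thus $a<b$ and $p=1+m/a$. Until section~\ref{mr}, we allow any real numbers $0<a<b$ and $p>1$, and a \emph{solution} is a nonnegative solution of \eqref{ode} on $\R$.

Let $d=b-a$. Then $P$ is symmetric about $-d/2$, where it attains its maximum over $[-b,a]$, and \eqref{sc} reads $P(-d/2)\ge p$. For $\xi>0$, write $P(i\xi)=\rho(\xi)e^{-i\theta(\xi)}$, where $\rho$ is increasing and
\[
\theta(\xi)=\sum_{j=0}^{m-1}\Bigl(\arctan\frac\xi{a_j}-\arctan\frac\xi{b_j}\Bigr)>0.
\]
The bounded fundamental solution $K$ of $P(\d_t)$ is the convolution of the densities $a_je^{a_jt}1_{t<0}$ and $b_je^{-b_jt}1_{t>0}$. It is positive and has integral one.

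\begin{lemma}\label{basic}
\textup{(a)} Every solution is bounded together with its first $2m$ derivatives, locally uniformly in $b$, and it satisfies $W=K*W^p$.

\textup{(b)} If $W\not\equiv0$ and $W(-\infty)=0$, then there are $c,\eta>0$ such that $W=ce^{at}+O(e^{(a+\eta)t})$ and $W'=ace^{at}+O(e^{(a+\eta)t})$ as $t\to-\infty$.

\textup{(c)} No nonzero solution tends to zero at both ends.
\end{lemma}

\begin{proof}
Test \eqref{ode} against translates of a high power of a cut-off function. H\"older's inequality bounds $\int W^p$ on unit intervals. So $W$ and $P(\d_t)W$ are bounded in $L^1$ on such intervals, which gives (a).

Partial fractions give $K=c_0e^{at}+O(e^{(a+\eta)t})$ on $\R$, with $c_0>0$, for any $0<\eta\le1$. If $F$ is bounded and $F=O(e^{(a+2\eta)t})$ at $-\infty$, it follows that
\begin{equation}\label{exp}
K*F=c_0e^{at}\int_\R e^{-a\tau}F(\tau)\,d\tau+O(e^{(a+\eta)t}).
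\end{equation}
Since the equilibrium $0$ is hyperbolic, $W$ and its derivatives are $O(e^{(a-\e)t})$ in case (b). We may thus take $F=W^p$ and $F=(W^p)'$.

In case (c), we also have decay $O(e^{-(b-\e)t})$ at $+\infty$. Then $U=e^{dt/2}W$ decays exponentially and solves $P(\d_t-d/2)U=e^{-(p-1)dt/2}U^p$. The operator on the left has only even derivatives. Multiplying by $U'$ and integrating, we get $\int e^{dt}W^{p+1}=0$.
\end{proof}

Derivatives and differences of solutions satisfy a linear equation
\begin{equation}\label{lin}
P(\d_t)w=V(t)w,\qquad V\ge0.
\end{equation}
Fix $\kappa>0$ so small that $P+\kappa$ has real roots $\la_1>\dots>\la_{2m}$. Put $y_1=w$ and $y_{j+1}=(\d_t-\la_j)y_j$. Then $y_{2m+1}$ is a positive multiple of $(-1)^my_1$, so $y=(y_1,\dots,y_{2m})$ solves a monotone cyclic feedback system. The same substitution turns $P(\d_t)W=\max(W,0)^p$ into such a system. For $w\not\equiv0$, let $N$ be the number of sign changes in $y_1,\dots,y_{2m+1}$. We call the integer $\ell=(m-N)/2$ the \emph{level} of $w$ at time $t$. We use three facts from \cite{MS}.

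\begin{itemize}
\item[(F1)] The level extends to a locally constant function on an open dense set of vectors $y$. The vector $y(t)$ lies outside this set only finitely many times, and the level strictly increases at each of them. Any time with $y_j=y_{j+1}=0$ is of this kind.
\item[(F2)] Let $V$ be periodic or constant, and let $\sigma_1\ge\dots\ge\sigma_{2m}$ be the real parts of the Floquet exponents. Let $I_\ell(V)$ be the interval spanned by $\sigma_{m-2\ell}$ and $\sigma_{m-2\ell+1}$, omitting indices out of range. Then $I_\ell$ lies strictly to the right of $I_{\ell-1}$, and the nonzero elements of the corresponding solution space $E_\ell(V)$ have constant level $\ell$.
\item[(F3)] The $\al$- or $\om$-limit set of a bounded orbit of the nonlinear system is either a periodic orbit, or it consists of equilibria and orbits which converge to equilibria at both ends.
\end{itemize}

By (F1), a nonzero locally uniform limit of solutions of level $\ell$ has level $\ell$. If $V$ is positive and periodic, we may also take $\kappa=0$, and by (F2) this does not change the levels of Floquet solutions.

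\begin{lemma}\label{roots}
One has $I_0(0)=[-b,a]$ and $I_0(1)=[-d,0]$. The roots of $P=p$ of level zero are real and lie in $(-d,0)$ if $P(-d/2)\ge p$. Otherwise, they are nonreal with real part $-d/2$. In either case, $\mu:=\sigma_m(p)<0$. Real roots of positive level exceed $a$. Finally, $\sigma_{m-1}(p)>0$ provided that
\begin{equation}\label{H}
\text{no }\xi>0\text{ satisfies }\theta(\xi)=2\pi\text{ and }\rho(\xi)\le p.
\end{equation}
\end{lemma}

\begin{proof}
For real $\la$, the function $e^{\la t}$ has $N=\#\{j:\la_j>\la\}$. Hence a real root of $P=V\ge0$ has level zero if and only if it lies in $[-b,a]$. By symmetry, $\sigma_m+\sigma_{m+1}=-d$. This proves all but the last assertion.

If $P(i\xi)=V>0$, take $w=\cos\xi t$ and $\kappa=0$. The phase advances by $\arg(i\xi-\la_j)\in(0,\pi)$ from $y_j$ to $y_{j+1}$, and these angles add up to $m\pi-\theta(\xi)$. So $i\xi$ has level $\theta(\xi)/2\pi$. Under \eqref{H}, the continuous function $\sigma_{m-1}(V)$ cannot vanish for $0\le V\le p$, and $\sigma_{m-1}(0)=a+1$.
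\end{proof}

\begin{lemma}\label{asy}
Suppose $V(t)\to V_\infty$ as $t\to+\infty$, and let $\ell$ be the eventual level of $w$. Then the limit points of $w(t+\cdot)/|y(t)|$ are nonzero elements of $E_\ell(V_\infty)$, and those of $t^{-1}\log|y(t)|$ lie in $I_\ell(V_\infty)$. The same holds as $t\to-\infty$.
\end{lemma}

\begin{proof}
A limit point solves the limiting equation and has constant level $\ell$. Its levels at $\pm\infty$ are those of its highest and lowest components in $\bigoplus E_k(V_\infty)$, so it lies in $E_\ell(V_\infty)$. Comparing $y$ with such limits on long intervals of fixed length gives the second claim.
\end{proof}

The level of a nonconstant solution $W$ will mean that of $W'$. We say that $W$ \emph{has level zero} if this is so at all times. The last three lemmas give:
\begin{itemize}
\item[(L1)] If $W(-\infty)=0$, the level is always $\ge0$.
\item[(L2)] If $W(-\infty)=1$, the level is always $\ge1$.
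\item[(L3)] If $W(+\infty)=0$, or if $W(+\infty)=1$ and \eqref{H} holds, the level is always $\le0$.
\item[(L4)] If $W(+\infty)=1$, the level is always $\le0$ if and only if $W-1=O(e^{(\mu+\e)t})$ at $+\infty$ for every $\e>0$.
\end{itemize}

\section{Solutions of level zero}\label{zero}
This section holds for every $m$. Its main result is Proposition \ref{ex}, which gives a unique solution of level zero. We begin with the shape of periodic solutions.

\begin{lemma}\label{per}
A nonconstant periodic solution with least period $2\pi/\om$ has exactly two critical points per period. Its level $\ell$ satisfies $|\theta(\om)-2\pi\ell|<\pi$.
\end{lemma}

\begin{proof}
Periodic solutions of \eqref{lin} have constant level, so their zeros are simple. Applying this to $W'$ and $W(\cdot+h)-W$, we see that $(W,W')$ is a regular Jordan curve. Its tangent $(W',W'')$ crosses the vertical direction only clockwise, so it does so exactly twice.

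Take $w=W'$ and $\kappa=0$, and rescale the period to $2\pi$. By Rolle's theorem, the number of zeros of $y_j$ is nondecreasing in $j$. So each $y_j$ has exactly two zeros per period, and those of $y_{j+1}$ interlace those of $y_j$. Choose intervals of positivity $J_j$ of $y_j$ such that $J_{j+1}$ contains the left end of $J_j$. Their midpoints satisfy $0<c_j-c_{j+1}<\pi$.

Number the nodal intervals of $y_j$ consecutively, starting from $J_j$. The number of the one containing a given generic $t$ increases by one from $j$ to $j+1$ if $y_j(t)y_{j+1}(t)<0$, and is otherwise unchanged. Hence $c_1-c_{2m+1}=N\pi$.

Since $y_j$ has mean zero, $\int y_j\cos(t-c_j)>0$. Its first harmonic therefore peaks at $c_j+e_j$ with $|e_j|<\pi/2$. Now $\arg(i\om-\la_j)\in(0,\pi)$ agrees modulo $2\pi$ with $c_j+e_j-c_{j+1}-e_{j+1}\in(-\pi,2\pi)$, so the two are equal. Summing, we get $m\pi-\theta(\om)=N\pi+e_1-e_{2m+1}$.
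\end{proof}

Let $W_k$ denote the Fourier coefficients of a periodic solution. Since $\int W'W^p=0$, we have
\begin{equation}\label{pop}
\sum_{k\ge1}k\,\rho(k\om)\sin\theta(k\om)\,|W_k|^2=0.
\end{equation}
If $d\le2$, the sum defining $\theta$ is less than $\arctan(\xi/a_0)+\arctan(\xi/a_1)<\pi$. Therefore
\begin{equation}\label{small}
\text{if }d\le2,\text{ then \eqref{H} holds and all periodic solutions are constant.}
\end{equation}
In what follows, $X=(W,W',\dots,W^{(2m-1)})$ and $X_*=(1,0,\dots,0)$.

\begin{prop}\label{nocyc}
No nonconstant periodic solution has level zero.
\end{prop}

\begin{proof}
Fix $a,p$ and let $B$ be the set of $b>a$ for which such a solution exists. By \eqref{small}, it suffices to show that $B$ is open and closed in $(a,\infty)$.

The substitution $w=e^{-dt/2}z$ makes \eqref{lin} formally self-adjoint, so its Floquet exponents are symmetric about $-d/2$. For the linearization at a periodic solution of level zero, this gives $\sigma_m=0$ and $\sigma_{m+1}=-d$. By (F2), the orbit is hyperbolic. It persists, with the same level, so $B$ is open.

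Next, we claim that each $b_0>a$ has a $\delta>0$ with the following property. If $|b-b_0|<\delta$, if $W$ has level zero and if $|X(t_0)-X_*|<\delta$, then $W(+\infty)=1$. Indeed, as $\delta\to0$, the limit points of $(W(t_0+\cdot)-1)/|X(t_0)-X_*|$ lie in $E_0(p)$, which decays because $\mu<0$. So for some fixed $T$ and small $\delta$, we have $|X(t_0+T)-X_*|\le\frac12|X(t_0)-X_*|$, and we may iterate.

Now let $b^{(k)}\in B$ tend to $b_0>a$, and translate the periodic solutions so that their maxima occur at $0$. These maxima are at least $1$ by Lemma \ref{basic}(a). A subsequence converges to a solution $W\not\equiv0$, which stays away from $X_*$ by the claim. So $W$ is nonconstant and has level zero. If the periods were unbounded, $W$ would be monotone near both ends by Lemma \ref{per}. It would then tend to $0$ at both ends, contrary to Lemma \ref{basic}(c). Hence $W$ is periodic and $b_0\in B$.
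\end{proof}

\begin{prop}\label{conv}
Let $W$ be a nonconstant solution. Assume either \textup{(i)} that $W$ has level zero, or \textup{(ii)} that \eqref{H} holds and all periodic solutions are constant. Then $W(-\infty)=0$, $W(+\infty)=1$ and $W$ has level zero.
\end{prop}

\begin{proof}
Let $\Omega$ be the $\al$- or $\om$-limit set of $W$. In case (i), the nonconstant solutions in $\Omega$ have level zero. In both cases, then, $\Omega$ contains no periodic orbit. By (F3), each nonconstant solution in $\Omega$ connects equilibria. It cannot start at $1$, by (L2) and, in case (ii), by (L3). By Lemma \ref{basic}(c), it must go from $0$ to $1$.

If $\Omega$ contained the hyperbolic equilibrium $0$ and another point, the Butler--McGehee lemma would give a nonzero solution in $\Omega$ tending to $0$ at $+\infty$. This is impossible, so $\Omega$ is a single equilibrium. Thus $W$ itself connects equilibria, and it goes from $0$ to $1$ for the same reasons. In case (ii), its level is zero by (L1) and (L3).
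\end{proof}

\begin{prop}\label{ex}
Up to translation, there is at most one solution of level zero. If $p=1+m/a$, there is exactly one.
\end{prop}

\begin{proof}
Suppose $V(-\infty)=0$ and $V(+\infty)=p$. By Lemma \ref{asy}, no nonzero solution of \eqref{lin} satisfies, for some $\eta>0$ and all $\e>0$,
\begin{equation}\label{both}
w=O(e^{(a+\eta)t})\ \text{ at }-\infty,\qquad w=O(e^{(\mu+\e)t})\ \text{ at }+\infty,
\end{equation}
since its level would drop from at least $1$ to at most $0$. Given two solutions of level zero, translate them so that the constants $c$ of Lemma \ref{basic}(b) agree. Their difference satisfies \eqref{both} by (L4), so they coincide.

For existence, let $B$ be the set of $b>a$ for which a solution of level zero exists. Choose an integer $n$ such that $b=\frac{n-2m}2-a$ satisfies $0<d\le2$. Equation \eqref{ee} has a positive regular radial solution for all $p\ge\frac{n+2m}{n-2m}$, see \cite{NY}. By \eqref{small} and Proposition \ref{conv}, this $b$ is in $B$. The set $B$ is closed in $(a,\infty)$, since we may normalize $W(0)=\frac12$ and pass to limits.

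To see that $B$ is open, we argue by transversality, in the spirit of \cite{FO}. A solution of level zero lies in the unstable manifold $\mathcal U$ of $0$, of dimension $m$. It also lies in the strong stable manifold $\mathcal S$ of $X_*$ associated with $\sigma_m,\dots,\sigma_{2m}$, of dimension $m+1$. Common tangent vectors correspond to solutions of the linearized equation which are $O(e^{(a-\e)t})$ at $-\infty$ and $O(e^{(\mu+\e)t})$ at $+\infty$. If two were independent, then by \eqref{exp} a combination would satisfy \eqref{both}. So the intersection is transversal, and it persists as $b$ varies. The new orbit solves $W=K*\max(W,0)^p$, so it is positive. It has level zero by (L1) and (L4).
\end{proof}

\begin{prop}\label{dich}
Let $p=1+m/a$ and let $W$ have level zero. If $P(-d/2)\ge p$, then $W'>0$ and $W<1$. Otherwise, $W-1$ and $W(\cdot+h)-W$ change sign infinitely often, for each $h\ne0$.
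\end{prop}

\begin{proof}
Suppose $P(-d/2)>p$. We use barriers of a type familiar from travelling waves \cite{D}. The function $Y=1-W$ solves $Y=K*f(Y)$, where $f(y)=1-(1-y)^p$ is increasing and $py-Cy^2\le f(y)\le py$ on $[0,1]$. Pick $0<\e<|\mu|$ with $P(\mu-\e)>p$. Since $K*e^{\la t}=e^{\la t}/P(\la)$ for $-b<\la<a$, the functions
\[
\min(1,e^{\mu t}),\qquad\max(0,e^{\mu t}-Me^{(\mu-\e)t})
\]
are a supersolution and a subsolution for large $M$. Iterating from the first gives a nonincreasing solution $Y$ between them. Then $1-Y$ has level zero by (L1) and (L4), so it is a translate of $W$. Thus $W'\ge0$. The case $P(-d/2)=p$ follows by taking limits, since $P(-d/2)$ is strictly increasing in $b$. Finally, $W'=K*(pW^{p-1}W')>0$.

Suppose $P(-d/2)<p$. The functions $W-1$ and $W(\cdot+h)-W$ solve \eqref{lin} with $V(-\infty)=1$ and $V(-\infty)=0$, respectively. Their growth rates at $-\infty$ are $0$ and $a$, so both start at level zero. By their decay at $+\infty$, they remain there. Since $E_0(p)$ consists of damped sinusoids, Lemma \ref{asy} gives infinitely many sign changes.
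\end{proof}

\section{Periodic solutions of positive level}\label{pos}
The main result of this section is Proposition \ref{eleven}. Its proof rests on the following inequality, which is modelled on those of Lebedev--Milin and Szeg\H o. Brackets denote averages over a period.

\begin{lemma}\label{ineq}
Let $p>1$ and let $g>0$ be smooth and $2\pi$-periodic with $\av g=1$. Put $z_k=|\av{ge^{-ikt}}|^2$ and $M=\max_{k\ge1}z_k$. Then
\[
\frac{\av{g^{1+1/p}}}{\av{g^{1/p}}}\ge1+\frac1p\Bigl(M+\sum_{k\ge1}\frac{z_k}k\Bigr).
\]
\end{lemma}

\begin{proof}
Call the numerator $A$ and the denominator $B$, and let $\eta=\frac{p+1}{2p}$. The sharp Hardy--Littlewood--Sobolev inequality on the circle \cite{L,B} states that
\[
A\ge(1+X)^\eta,\qquad X=2\sum_{k\ge1}\gamma_kz_k,\qquad\gamma_k=\prod_{j=0}^{k-1}\frac{j+1/(p+1)}{j+p/(p+1)}.
\]
Here $\gamma_1=1/p$. With $\delta=\frac{p-1}{p+1}$, the $j$th factor is $\frac{2j+1-\delta}{2j+1+\delta}$. For $j\ge1$, its logarithm is concave in $\delta\in[0,1]$, so the factor is at least $(\frac j{j+1})^\delta$. Hence
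\begin{equation}\label{gam}
p\gamma_k\ge k^{-\delta}\ge\frac1k\Bigl(1+\frac{\log k}p\Bigr).
\end{equation}

To bound $B$, translate $g$ so that $\av{g\cos t}=\sqrt{z_1}$. Let $\e=1-1/p$, $\nu=1/(p-1)$, $r=\e\sqrt{z_1}$ and $h=|1-re^{it}|^2$. Since $(\nu+j)^2\le(1+j)(\nu^2+j)$, Parseval's identity gives $\av{h^{-\nu}}\le(1-r^2)^{-\nu^2}$. By H\"older's inequality,
\[
B^p\le\av{gh}\av{h^{-\nu}}^{1/\nu}\le\bigl(1-\e(2-\e)z_1\bigr)(1-\e^2z_1)^{-\nu}\le e^{-\e z_1}.
\]
The last step follows by expanding the logarithms in powers of $z_1$. Thus $B\le(1+2z_1/p)^{\eta-1}$.

Averaging $g$ over the shifts $2\pi j/k$ decreases $A$ and increases $B$. After rescaling, it also replaces $z_1$ by $z_k$. With $Y=2M/p$, we get $A\ge(1+Y)^\eta$ and $B\le(1+Y)^{\eta-1}$. Since $\eta\ge\frac12$, it follows that
\[
A/B\ge1+Y,\qquad(A/B)^2\ge(1+X)(1+Y).
\]
Let $Z=\frac2p\sum z_k/k$. We must show $A/B\ge1+\frac12(Y+Z)$, which is clear if $Z\le Y$. Otherwise, $z_k\le1$ and \eqref{gam} give
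\[
\frac{(Z-Y)^2}4\le\frac1{p^2}\Bigl(\sum_{k\ge2}\frac{z_k}k\Bigr)^2\le\frac2{p^2}\sum_{k\ge2}\frac{z_k\log k}k\le X-Z.
\]
Hence $(1+X)(1+Y)\ge(1+Z)(1+Y)+\frac14(Z-Y)^2=(1+\frac12(Y+Z))^2$.
\end{proof}

Next, we estimate the symbol. The decimals below come from evaluating elementary functions at the indicated points. Define
\[
\theta_0(\om)=\frac\pi2+\sum_{j=1}^{10}\arctan\frac\om j,\qquad G_0(\om)=\frac{11}\om\prod_{j=1}^{10}\Bigl(1+\frac{\om^2}{j^2}\Bigr)^{-1/2},
\]
and note that $\vt_1:=\theta_0(2)=6.156\ldots$ and $G_0(2)=1.018\ldots$

\begin{lemma}\label{est}
Let $m\le11$ and $p\le1+m/a$. Given $\om>0$, put $\vt=\theta(\om)$ and $G_k=p/\rho(k\om)$.

\textup{(a)} For $k\ge3$, one has $\rho(k\om)\ge k^\nu\rho(\om)$, where $\nu=(0.72\vt-0.374)/\log3$.

\textup{(b)} If $4.6\le\vt\le\vt_1$, then
\[
G_1\le e^{6.18-\vt},\qquad G_2\le e^{7.09-1.6\vt},\qquad G_3\le e^{7.22-1.96\vt}.
\]

\textup{(c)} If $\vt\ge\vt_1$, then $G_1\le1.019\,e^{-(\vt-\vt_1)/5}$, $G_2\le0.064$ and $G_3\le0.008$.
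\end{lemma}

\begin{proof}
Let $\theta_+,\rho_+$ be obtained from $\theta,\rho$ by dropping the factors involving $b$. With $\chi_j=\arctan(\om/a_j)$, we have $\theta_+(\om)=\sum\chi_j\ge\vt$ and
\[
\log\frac{\rho(k\om)}{\rho(\om)}\ge\log\frac{\rho_+(k\om)}{\rho_+(\om)}=\sum_jD_k(\chi_j),
\]
where $D_k(\chi)=\frac12\log(1+(k^2-1)\sin^2\chi)$. We shall use the linear bounds
\begin{equation}\label{tan}
\begin{array}{ll}
D_3\ge0.72\chi-0.034&\text{on }[0,\pi/2],\\
D_2\ge0.6\chi-0.25,\quad D_3\ge0.96\chi-0.41&\text{on }[0,\pi/2],\\
D_2\ge0.6\chi-0.066,\quad D_3\ge0.96\chi-0.063&\text{on }[0,\arctan2].
\end{array}
\end{equation}
Each $D_k$ is first convex and then concave. So each bound need only be checked at the right endpoint and at the first point where the slopes agree. For the slopes $0.72$, $0.6$, $0.96$, the latter is $\chi\approx0.0974$, $0.2450$, $0.1407$. Since $D_k$ is convex in $\log k$ and $D_1=0$, the first bound gives (a).

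\emph{Step 1: reduction to $m=11$.} Define $\Gamma_k(m,a,\vt)=(1+m/a)/\rho_+(k\xi)$, where $\theta_+(\xi)=\vt$. Then $G_k\le\Gamma_k$, and $\Gamma_k$ is decreasing in $\vt$. If $m$ is increased by one with $a,\vt$ fixed, the new vector of angles is majorized by the old one with a zero appended. For $k\le3$, the function $\frac12\log(1+k^2\tan^2\chi)$ is convex, because $1+(3-k^2)x^2+k^2x^4\ge0$. So $\Gamma_1,\Gamma_2,\Gamma_3$ increase with $m$. It suffices to bound them for $m=11$, and from now on $\om$ is defined by $\theta_+(\om)=\vt$.

\emph{Step 2: if $\vt\le\vt_1$, then $\om\le a+2$.} Put $s=1/(a+2)\in(0,\frac12]$ and $u_j=1+js$ for $-2\le j\le8$. Then $\theta_+(a+2)=\sum\operatorname{arccot}u_j$ is convex in $s$. At $s=\frac12$, its value is $\vt_1$ and its derivative is negative, because
\begin{equation}\label{sum}
\sum_{j=0}^{10}\frac{j-2}{j^2+4}=0.022\ldots>0.
\end{equation}
Thus $\theta_+(a+2)\ge\vt_1$, as needed.

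\emph{Step 3: if $\vt\le\vt_1$, then $\Gamma_1$ is nonincreasing in $a$.} Let $S=\sum(a_j+i\om)^{-1}$. Since $\Gamma_1=\prod(a_j+1)/|a_j+i\om|$ and $\vt=\sum\arg(a_j+i\om)$, we have
\[
\frac{\d\log\Gamma_1}{\d a}\Big|_\vt=\sum_j\frac1{a_j+1}-\frac1{\re(1/S)}.
\]
As a function of $z=a+i\om$, the reciprocal $1/S$ equals $z/11+C-\sum c_j/(z+\zeta_j)$ with $C$ real and $c_j,\zeta_j>0$. So $\re(1/S)$ increases with $\om$. Moreover, $1/\re(1/S)\ge2|\im S|$. By Step 2, it suffices to prove $2|\im S|\ge\sum(a_j+1)^{-1}$ at $\om=a+2$. This is the inequality
\[
\sum_{j=-2}^8\tau_j\ge0,\qquad\tau_j=\frac{2-j^2s}{(1+u_j^2)(u_j+s)}.
\]
With $v=1-2s$, we have
\[
\tau_{-2}=\frac{4v}{(1+v)(1+v^2)},\qquad\tau_{-1}\ge1,\qquad\tau_0=\frac1{1+s},\qquad\tau_1,\tau_2\ge0.
\]
If $s\le\frac13$, then $\tau_{-2}+\tau_{-1}+\tau_0\ge0.9+1+0.75$. The bound $u(1+u^2)\ge13u-16$ gives $-\tau_j\le j/13$ for $3\le j\le8$, and $33/13<2.65$. If $s\ge\frac13$, then $s(\tau_{-2}+\tau_{-1}+\tau_0)\ge s(2.7v+\frac53)\ge\frac56$. Each of the last six terms satisfies $-s\tau_j\le(u_j-1)^2/(u_j(1+u_j^2))<\frac5{36}$. The inequality follows in both cases.

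\emph{Step 4.} Let $4.6\le\vt\le\vt_1$. Letting $a\to0$, we obtain $\Gamma_1\le G_0(\xi)$, where $\theta_0(\xi)=\vt$ and so $1\le\xi\le2$. Now
\[
\xi\,(\log G_0+\theta_0)'=-1+\sum_{j=1}^{10}k(\xi/j),\qquad k(x)=\frac{x-x^2}{1+x^2}.
\]
The function $k$ is concave on $[0,1]$ and convex on $[1,2]$. Replacing $k(\xi)$ by its tangent at $2$, we get a concave lower bound. It exceeds $0.15$ at $\xi=1$, and it is positive at $\xi=2$ by \eqref{sum}. Hence $\log\Gamma_1+\vt\le\log G_0(2)+\vt_1<6.18$.

By Step 2, $\chi_j\le\arctan2$ for $j\ge1$. So \eqref{tan} gives $\sum D_2(\chi_j)\ge0.6\vt-0.91$ and $\sum D_3(\chi_j)\ge0.96\vt-1.04$. This proves (b).

Part (c) follows from the bounds at $\vt_1$, from monotonicity, and from
\[
\frac{d\log\rho_+}{d\theta_+}=\frac{\sum\sin^2\chi_j}{\sum\sin\chi_j\cos\chi_j}\ge\frac{4\theta_+}{11\pi^2}>\frac15\qquad\text{for }\theta_+\ge\vt_1.\qedhere
\]
\end{proof}

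\begin{prop}\label{eleven}
If $m\le11$ and $p\le1+m/a$, then \eqref{H} holds and all periodic solutions are constant.
\end{prop}

\begin{proof}
Condition \eqref{H} follows from Lemma \ref{est}(c) with $\vt=2\pi$. Suppose $W$ is nonconstant with least period $2\pi/\om$. By Lemma \ref{per} and Proposition \ref{nocyc}, $\vt=\theta(\om)>\pi$. Rescale the period to $2\pi$.

\emph{Step 1: $\vt>4.625$.} By Lemma \ref{per}, we may translate so that the antiperiodic functions $w=W(\cdot+\pi)-W$ and $F=W^p(\cdot+\pi)-W^p$ are positive on $(0,\pi)$. We have
\[
w(t)=\int_0^\pi L(t-\tau)F(\tau)\,d\tau,\qquad L(t)=\frac1\pi\sum_{k\text{ odd}}\frac{e^{ikt}}{P(ik\om)}.
\]
Here $L$ is the periodic solution of $P(\om\d_t)L=\delta_0-\delta_\pi$. By mollification and Rolle's theorem, it changes sign at most twice per period. It is also antiperiodic and piecewise analytic. So there is $t_0\in[0,2\pi)$ with $L\ge0$ on $[t_0,t_0+\pi]$ and $L\le0$ on $[t_0-\pi,t_0]$, with only isolated zeros. Then $w(t_0)<0$, so $t_0\in(\pi,2\pi)$ and $L(0)\ge0$. If $\nu>1$ is a lower bound for the exponent in Lemma \ref{est}(a), this yields
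\[
-\cos\vt\le\sum_{k=3,5,\dots}k^{-\nu}\le3^{-\nu}+\frac{4^{1-\nu}}{2(\nu-1)}.
\]
We apply this three times. From $\vt>\pi$, we get $\nu=1.7$, $-\cos\vt<0.43$ and $\vt>4.26$. Then $\nu=2.45$ gives $-\cos\vt<0.115$ and $\vt>4.59$. Finally, $\nu=2.66$ gives $-\cos\vt<0.085$ and $\vt>4.625$. So $\psi:=2\pi-\vt<1.66$.

\emph{Step 2.} Apply Lemma \ref{ineq} to $g=W^p/\av{W^p}$, and note that $M>0$. Since $\av W=\av{W^p}$, the left side of that inequality is
\[
\frac{\av{W\cdot W^p}}{\av{W^p}^2}=1+\frac2p\sum_{k\ge1}G_k\cos\theta(k\om)\,z_k.
\]
Also, \eqref{pop} says $\sum kG_k\sin\theta(k\om)z_k=0$. As in Popov's stability criterion, we add a multiple $q\ge0$ of this identity. With
\[
\Pi_k=G_k\bigl(\cos\theta(k\om)+qk\sin\theta(k\om)\bigr),
\]
we find $\sum(\Pi_k-\frac1{2k})z_k\ge M/2$. Therefore
\begin{equation}\label{key}
\sum_{k\ge1}\Bigl(\Pi_k-\frac1{2k}\Bigr)_+\ge\frac12\qquad\text{for every }q\ge0.
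\end{equation}

\emph{Step 3.} We have $\Pi_1=G_1(\cos\psi-q\sin\psi)$ and $\Pi_k\le\Lambda_k:=G_k\sqrt{1+q^2k^2}$. Lemma \ref{est} gives the following upper bounds.
\[
\begin{array}{c|c|ccc}
\text{range of }\psi&q&\Pi_1&\Lambda_2&\Lambda_3\\\hline
\psi\le0.02&0&0.999&0.07&0.01\\
{[0.02,\ 2\pi-\vt_1]}&1&0.999&0.15&0.03\\
{[2\pi-\vt_1,\ 0.5]}&1&0.91&0.26&0.06\\
{[0.5,\ 1.05]}&1&0.60&0.62&0.16\\
{[1.05,\ 1.45]}&1/3&0.54&0.64&0.16\\
{[1.45,\ 1.66]}&0&0.47&0.74&0.16
\end{array}
\]
The first two rows use part (c), and the others use part (b). In the last four rows, $e^\psi(\cos\psi-q\sin\psi)$ is decreasing. So it suffices to evaluate the bound for $\Pi_1$ at the left endpoint, and those for $\Lambda_2,\Lambda_3$ at the right one.

Since $\log\rho(k\om)$ is convex in $\log k$ and $\nu>2$, we have $G_k\le(3/k)^2G_3$ for $k\ge3$. Hence $\Lambda_k\le3\Lambda_3/k<1/(2k)$, and only $k=1,2$ contribute to \eqref{key}. In every row, their contribution is less than $\frac12$. This is a contradiction.
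\end{proof}

\section{Main results}\label{mr}
We now return to \eqref{ee}. If \eqref{sc} holds, let $\gamma_*$ be the root of $Q(\gamma)=pQ(\al)$ in $(\al,\frac{n-2m}2]$. Otherwise, let $\gamma_*=\frac{n-2m}2$. In both cases, $\gamma_*=\al-2\mu$. We call a positive regular radial solution \emph{principal} if $\phi-\Phi=O(|x|^{-\gamma_*+\e})$ at infinity for every $\e>0$.

\begin{theorem}\label{main}
Let $m\ge2$, $n>2m$ and $p>\frac{n+2m}{n-2m}$. For each $c>0$, there is exactly one principal solution $\phi_c$ with $\phi_c(0)=c$.

\textup{(a)} If \eqref{sc} holds, then each $\phi_c$ is stable, and $\phi_c<\phi_{c'}<\Phi$ whenever $c<c'$.

\textup{(b)} If \eqref{sc} fails, then each $\phi_c$ is unstable, and it intersects $\Phi$ and every other $\phi_{c'}$ infinitely many times.
\end{theorem}

\begin{proof}
By Lemma \ref{basic}(b), a positive solution with $W(-\infty)=0$ gives a function $\phi$ with a finite positive limit at the origin. Since $n>2m$, it solves \eqref{ee} across the origin and is regular. By (L1), (L4) and Proposition \ref{conv}, principal solutions correspond exactly to solutions of level zero, and scaling corresponds to translation. Existence, uniqueness and the intersection properties now follow from Propositions \ref{ex} and \ref{dich}.

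Finally, $p\phi^{p-1}=pQ(\al)|x|^{-2m}W^{p-1}$. In case (a), we have $W<1$, so stability follows from the Hardy--Rellich inequality. In case (b), we have $W\to1$. Instability follows by dilating a test function in $C_c^\infty(\R^n\setminus\{0\})$ which nearly attains the best constant.
\end{proof}

\begin{theorem}\label{uniq}
Let $n>2m$ and $p>\frac{n+2m}{n-2m}$. Assume that $m\le11$, or that $m$ is arbitrary and $\al\ge\frac{n-2m}2-2$. Then every positive radial solution of \eqref{ee} in $\R^n\setminus\{0\}$ is either $\Phi$ or one of the $\phi_c$. In particular, regular radial solutions are unique up to scaling, are asymptotic to $\Phi$, and obey the dichotomy of Theorem \ref{main}.
\end{theorem}

\begin{proof}
By Proposition \ref{eleven} or by \eqref{small}, we are in case (ii) of Proposition \ref{conv}. So $W$ is either identically $1$ or of level zero.
\end{proof}

\begin{theorem}\label{fail}
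Let $m\ge12$. If $p\ge p_0(m)$ and $n\ge n_0(m,p)$, then \eqref{sc} holds, and \eqref{ee} has a two-parameter family of stable, positive, regular radial solutions with $\phi(0)=1$ and $\phi/\Phi\to1$ at infinity. Each of them, apart from $\phi_1$, intersects $\Phi$ and each of its own nontrivial rescalings infinitely many times.
\end{theorem}

\begin{proof}
As $p\to\infty$, we have $a\to0$ and
\[
\theta_+(2)\to\frac\pi2+\sum_{j=1}^{m-1}\arctan\frac2j,\qquad\frac p{\rho_+(2)}\to\frac m2\prod_{j=1}^{m-1}\Bigl(1+\frac4{j^2}\Bigr)^{-1/2}.
\]
Both limits increase with $m$. For $m=12$, they are $6.336\ldots>2\pi$ and $1.09\ldots>1$. Fix $p$ such that $\theta_+(2)>2\pi$ and $\rho_+(2)<p$.

As $n\to\infty$, we have $P(-d/2)\to\infty$, so \eqref{sc} is eventually strict. Also, $(\theta,\rho)\to(\theta_+,\rho_+)$ locally in $C^1$. For large $n$, therefore, $\theta'>0$ on $\{\rho\le p\}$. There is then exactly one $\xi$ with $\theta(\xi)=2\pi$ and $\rho(\xi)\le p$, and it satisfies $\rho(\xi)<p$.

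At $V=\rho(\xi)$, the roots of $P=V$ of level one are $\pm i\xi$. They move to the left as $V$ increases, because $\re(P'/P)(i\xi)=-\theta'(\xi)<0$. They cannot return to the imaginary axis for $V\le p$. By Lemma \ref{roots}, the roots of $P=p$ of level one are thus nonreal, with negative real part.

The strong stable manifold of $X_*$ associated with $\sigma_{m-2},\dots,\sigma_{2m}$ has dimension $m+3$ and contains $\mathcal S$. So it meets $\mathcal U$ transversally along the orbit of level zero, in a manifold of dimension three. This gives a two-parameter family of orbits from $0$ to $1$, uniformly close to that orbit. They are positive as before, and we normalize them by $\phi(0)=1$. Since $\sup W$ is close to $1$ and \eqref{sc} is strict, they are stable.

Let $W$ be one of them, not of level zero. The functions $W-1$ and $W(\cdot+h)-W$, $h\neq0$, have eventual level at most one by their decay. If either had eventual level at most zero, we would get $W-1=O(e^{(\mu+\e)t})$, by summation in the second case. This contradicts (L4). So both have eventual level one, and they oscillate by Lemma \ref{asy}.
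\end{proof}

Our last result concerns subcritical exponents and does not assume symmetry.

\begin{theorem}\label{gs}
Let $2\le m\le11$, $n>2m$ and $\frac n{n-2m}<p<\frac{n+2m}{n-2m}$. If $u$ is a positive classical solution of \eqref{ee} in a punctured ball centred at $0$, then either the singularity is removable, or $u(x)/\Phi(x)\to1$ as $x\to0$.
\end{theorem}

\begin{proof}
We use three known facts for this range of $p$. First, $|\nabla^ju|\le C|x|^{-\al-j}$ near $0$ for $j<2m$ \cite[Theorem 1.1]{HLY}. Second, nonnegative solutions in $\R^n\setminus\{0\}$ are radial; see \cite{Y2} and \cite[Proposition 2.2]{HLY}. Third, $u$ is, near $0$, the sum of a smooth function and the Green potential of $u^p$ in a small ball \cite[Lemma 3.2]{HLY}.

By the first fact, the rescalings $r^\al u(rx)$ are precompact as $r\to0$. Their limit set $\Omega$ is compact, connected and chain recurrent for the scaling flow. By the second fact, its elements are radial. With $t=-2\log|x|$, they solve \eqref{ode} with
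\[
a=\frac{n-2m-\al}2<b=\frac\al2,\qquad p=1+\frac mb<1+\frac ma.
\]
By Propositions \ref{conv}, \ref{ex} and \ref{eleven}, the solutions of this equation are $0$, $1$ and at most one orbit from $0$ to $1$. Only the two equilibria are chain recurrent. So $\Omega=\{\Phi\}$ or $\Omega=\{0\}$.

In the second case, $u^{p-1}=o(|x|^{-2m})$. Given $\e>0$, the third fact gives a ball $B$ in which
\[
u(x)\le C_\e+\e\int_B|x-y|^{2m-n}|y|^{-2m}u(y)\,dy.
\]
For $0<\gamma<n-2m$, the integral operator maps $|x|^{-\gamma}$ to at most $C_\gamma|x|^{-\gamma}$. Fix such a $\gamma<2m/p$ and take $\e$ small. Iterating from $u\le C|x|^{-\al}$, we obtain $u\le C|x|^{-\gamma}$. The potential of $u^p$ is then bounded, so the singularity is removable.
\end{proof}

\end{document}
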